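\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\CB}{\mathcal B}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Ch}{Ch}
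\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Spherical Whittaker inductions]{Uniqueness of spherical Whittaker inductions: the archimedean case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every even nilpotent orbit of a reductive group defines a mixed model. For split adjoint simply laced groups over $\R$ or $\C$, we decide the uniqueness of all such models that are spherical. Uniqueness holds, except for three models with reductive part $G_2$, where it fails. The proof rests on a general descent theorem, which determines relative characters by their restriction to the open Bruhat cell without any stratification of its boundary.
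\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

Many periods in the theory of automorphic $L$-functions are taken over subgroups that are neither unipotent nor reductive. The Shalika, Bessel and Ginzburg-Rallis periods are examples. Their local counterparts are called mixed models, and the first question about such a model is whether it is unique.

Jiang, Sun and Zhu \cite{JSZ} proved the uniqueness of archimedean Ginzburg-Rallis models. Their declared second aim was to reduce the uniqueness of mixed models to that of linear models, where the subgroup is reductive, and they pointed out that no general technique for this was available. Progress has been made one model at a time. Archimedean Shalika models are treated in \cite{AGJ}, Bessel models in \cite{JSZ2}, and unitary Ginzburg-Rallis models in \cite{GMZ}. Over $p$-adic fields, see \cite{Ni} for the generalized Shalika model of $\SO_{4n}$, \cite{JLX} for the Ginzburg-Rallis model, and \cite{Ge} for five further models on the list of Wan and Zhang \cite{WZ}. The method of \cite{JSZ} and its successors is to cut the complement of the open Bruhat cell into strata and to dispose of these one by one. For the group $E_7$, the analysis in \cite{Ge} starts from $52416$ relative positions.

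In this paper we give a general reduction to linear models, and we use it to settle the uniqueness problem for a complete class of mixed models.

Let $\K$ be $\R$ or $\C$, and fix a nontrivial unitary character $\psi$ of $\K$. Let $G$ be an adjoint semisimple group over $\K$, with Lie algebra $\g$ and Killing form $\la\,,\,\ra$. Let $(e,h,f)$ be a nonzero $\mathfrak{sl}_2$-triple in $\g(\K)$ which is \emph{even}, that is, the eigenvalues of $\operatorname{ad}h$ are even. Denote by $P=LU$ the parabolic subgroup given by the nonnegative eigenvalues, and by $S_0\subset L$ the centralizer of the triple. Put
\[
 S=S_0\ltimes U,\qquad \chi_S(s_0u)=\psi(\la f,\log u\ra)\quad(s_0\in S_0(\K),\ u\in U(\K)).
\]
The triple $(G,S,\chi_S)$ is the \emph{Whittaker induction} of the linear model $(L,S_0)$. It is \emph{spherical} if $S$ has an open orbit on the flag variety of $G$ over $\C$. For simply laced $G$ the spherical cases are listed in Table \ref{table}. Apart from the models named above, they include one model of $E_7$ and one of $E_8$ with $S_0=F_4$.

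\begin{thm}\label{thmA}
Let $G$ be a split adjoint simple group of type $A$, $D$ or $E$ over $\K$, and let $(G,S,\chi_S)$ be a spherical Whittaker induction.
\begin{itemize}
\item[(a)] If $S_0$ is not of type $G_2$, then
\[
 \dim\Hom_{S(\K)}(\pi,\chi_S)\le 1
\]
for every irreducible Casselman-Wallach representation $\pi$ of $G(\K)$.
\item[(b)] If $S_0$ is of type $G_2$, which happens for one orbit in each of $E_6$, $E_7$ and $E_8$, then this inequality fails for some $\pi$.
\end{itemize}
\end{thm}

For Whittaker models, Bessel models, Shalika models of general linear groups and the Ginzburg-Rallis model, part (a) is contained in, or is a variant for adjoint groups of, the results of \cite{Sh,JSZ2,AGJ,JSZ}. We quote these results for rows 0 and 1 of Table \ref{table}, and prove all the other rows here. We know of no earlier archimedean result in the literature for rows 4, 5, 6 and 8, or for the groups $D_6$ and $E_7$ in row 7.

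The main work lies in the next theorem, which holds for all real forms. Let $w\in G(\K)$ be the Weyl element of the triple, and let $\Omega=ULwU$ be the open $P$-$P$ double coset. We consider generalized functions $T$ on $G(\K)$ such that
\begin{equation}\label{equiv}
 T(sxs')=\chi_S(s)\chi_S(s')\,T(x)\quad\text{for all }s,s'\in S(\K).
\end{equation}
By a \emph{hook of type $A$} we mean an orbit in row 1 of the table.

\begin{thm}\label{thmB}
Let $G$ be any $\K$-form of an adjoint simple group of type $A$, $D$ or $E$. Let $(G,S,\chi_S)$ be a spherical Whittaker induction which is not a hook of type $A$. If $T$ is $Z(\g)$-finite, satisfies \eqref{equiv} and vanishes on $\Omega(\K)$, then $T=0$.
\end{thm}

When $f$ is regular this is due to Shalika \cite{Sh}. The reduction of mixed models to linear models follows at once.

\begin{cor}\label{corC}
In the setting of Theorem \ref{thmB}, let $\sigma$ be an anti-automorphism of $G$ over $\K$ which preserves $S$, $\chi_S$ and $Lw$. Assume that every tempered bi-$S_0(\K)$-invariant generalized function on $L(\K)w$ is $\sigma$-invariant. Then
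\[
 \dim\Hom_{S(\K)}(\pi,\chi_S)\cdot\dim\Hom_{S(\K)}(\pi^\vee,\chi_S^{-1})\le1
\]
for every irreducible Casselman-Wallach representation $\pi$ of $G(\K)$.
\end{cor}

The proof of Theorem \ref{thmB} has three steps.

\smallskip\noindent (a) The ordinary characteristic variety of $T$ does not see the character $\chi_S$. The characteristic variety for the Kazhdan filtration does see it, but this filtration is not bounded below, so that variety might be empty. We show that it is not, by interpolating between the two filtrations (Theorem \ref{support}).

\smallskip\noindent (b) This variety is a union of components of a twisted Steinberg variety. We give a criterion, in terms of the Slodowy slice at $f$, for each such component to meet $\Omega$ (Proposition \ref{criterion}). Steps (a) and (b) apply to groups of every type.

\smallskip\noindent (c) We verify the criterion. In each exceptional case at most six subvarieties of the slice have to be examined.

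\smallskip
The Kazhdan filtration is a standard tool for finite $W$-algebras \cite{GG}. Comparing characteristic varieties along a family of filtrations is the idea behind the slopes of a $D$-module \cite{La,ACG}. The untwisted Steinberg variety was used by Aizenbud, Gourevitch and Minchenko \cite{AGM} to prove that relative characters are holonomic. What is new here is the use of these tools to control supports.

The paper is organized as follows. Section \ref{gen} collects known facts. Section \ref{table-sec} lists the spherical cases and studies their slices. Step (a) is carried out in Section \ref{char}, and steps (b) and (c) in Section \ref{lag}, where Theorem \ref{thmB} is proved. Section \ref{linear} treats the linear models, and Section \ref{proofA} proves Corollary \ref{corC} and Theorem \ref{thmA}. Section \ref{misc} records some consequences and says what is left open.

\section{Generalities}\label{gen}

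\subsection{Notation}
Algebraic groups, varieties and Lie algebras are taken over $\C$ unless $\K$-points are indicated. When $\K=\C$, algebraic differential operators act on generalized functions as holomorphic operators.

Write $\g=\bigoplus\g_{2j}$ for the grading by $h$, and let $\rho$ be the cocharacter of $G$ which acts on $\g_{2j}$ by $t^j$. The triple integrates to a homomorphism $\PGL_2\to G$. In particular $w^2=1$ and $\exp(f)\in\Omega$. Let $\bar P=L\bar U$ be opposite to $P$. We write $Z(X)$ for the centralizer in $G$ of $X\in\g$. For a cocharacter $\gamma$, put
\[
 P_\gamma=\{g\in G\mid \lim_{t\to0}\gamma(t)g\gamma(t)^{-1}\text{ exists}\}.
\]
Dimensions, centralizers and closure relations of nilpotent orbits are taken from \cite[\S13.1]{Ca} and \cite{CM}.

\subsection{Initial ideals}
Let $A_n$ be the Weyl algebra with generators $x_i,\partial_i$. A \emph{weight} is a vector $\omega=(u,v)\in\R^{2n}$ with $u_i+v_i>0$ for all $i$; negative entries are allowed. Give $x_i$ degree $u_i$ and $\partial_i$ degree $v_i$. The associated graded ring is a polynomial ring in $2n$ variables. For a left ideal $I$, let $\ini_\omega I$ be the ideal of top degree parts of its elements.

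\begin{lem}\label{initial}
Let $I$ be a left ideal of $A_n$ and let $\omega$ be a weight.
\begin{itemize}
\item[(a)] If $\omega$ is rational, every irreducible component of the zero set of $\ini_\omega I$ has dimension at least $n$.
\item[(b)] If $\omega'\in\R^{2n}$, then $\ini_{\omega+\varepsilon\omega'}I=\ini_{\omega'}(\ini_\omega I)$ for all small $\varepsilon>0$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is the main theorem of \cite{Sm}. Part (b) is standard in the theory of Gr\"obner fans \cite{ACG}, and we recall why. Homogenize $A_n$ by the relations $[\partial_i,x_i]=z^2$, where $z$ is central of weight $0$. Let $I'$ be the homogenization of $I$. Its initial ideals all have the same Hilbert function, and specialize at $z=1$ to those of $I$. Choose finitely many homogeneous $D_i\in I'$ such that the $\ini_{\omega'}\ini_\omega D_i$ generate $\ini_{\omega'}\ini_\omega I'$. For small $\varepsilon$ these generators equal $\ini_{\omega+\varepsilon\omega'}D_i$. This gives one inclusion, and the Hilbert functions give equality.
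\end{proof}

\subsection{Representations}
We use the Gelfand-Kazhdan criterion of \cite{SZ} in the following form; see also \cite[Proposition 10.1]{JSZ}.

\begin{prp}\label{GK}
Let $\sigma$ be a continuous anti-automorphism of $G(\K)$. Assume that every tempered $Z(\g)$-finite generalized function satisfying \eqref{equiv} is $\sigma$-invariant. Then the inequality in Corollary \ref{corC} holds for all irreducible Casselman-Wallach representations.
\end{prp}

We also use that $G$ has a Chevalley involution $C$, defined over $\K$, with $\pi\circ C\cong\pi^\vee$ for all irreducible $\pi$. For $\K=\R$ this is a theorem of Adams \cite{Ad}. For $\K=\C$ any Chevalley involution has this property, since it sends each semisimple element to a conjugate of its inverse.

\section{Spherical Whittaker inductions}\label{table-sec}

\subsection{The list}
Let $\g^e$ be the centralizer of $e$, and set
\[
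 \Sigma=f+(\g^e\cap\s_0^\perp).
\]
The action map $U\times(f+\g^e)\to f+\mathfrak p$ is an isomorphism \cite{GG}. It restricts to an isomorphism
\begin{equation}\label{slice}
 U\times\Sigma\cong f+\s^\perp .
\end{equation}
The \emph{Kazhdan action} $X\mapsto t\Ad(\rho(t))X$ of $\GL_1$ preserves nilpotent orbits and commutes with $S_0$. It acts on $\g^e\cap\g_{2j}$ with weight $j+1$, and so contracts $\Sigma$ to $f$.

Write $\g^e\cap\s_0^\perp=\fa\oplus N$, where $\fa$ is the space of $S_0^0$-invariants and $N$ is its invariant complement. Table \ref{table} gives $N$ and the integers $j$ for which it meets $\g_{2j}$. The symbol $J$ denotes a simple Jordan algebra and $J_0$ its traceless part. By $\mathrm{Alt}_{2n}$ we mean the Jordan algebra of self-adjoint operators on a symplectic space of dimension $2n$. In all rows $S_0$ is connected.

\begin{table}[ht]
\small
\begin{tabular}{c|l|l|l|l|l}
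 &$G$&orbit of $f$&$S_0$&$N$&$j$\\\hline
0&any&regular&$1$&$0$&\\
1&$A_{2r+k}$&$[2r+1,1^k]$, $r,k\ge1$&$\GL_k$&$\C^k\oplus(\C^k)^*$&$r$\\
2&$D_n$&$[2r+1,1^k]$, $k\ge3$ odd&$\SO_k$&$\C^k$&$r$\\
3&$A_{2n-1}$&$[2^n]$&$\PGL_n$&$J_0$, $J=M_n$&$1$\\
4&$D_{2n}$&$[2^{2n}]$&$\PSp_{2n}$&$J_0$, $J=\mathrm{Alt}_{2n}$&$1$\\
5&$E_7$&$(3A_1)''$&$F_4$&$J_0$, $\dim J=27$&$1$\\
6&$E_6$&$D_4$&$\PGL_3$&$J_0$, $J=M_3$&$3$\\
 &$E_7$&$D_4$&$\PSp_6$&$J_0$, $J=\mathrm{Alt}_6$&$3$\\
 &$E_8$&$D_4$&$F_4$&$J_0$, $\dim J=27$&$3$\\
7&$A_5$&$[3,3]$&$\PGL_2$&$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$&$1,2$\\
 &$D_6$&$[6,6]$&$\PGL_2$&$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$&$2,4$\\
 &$E_7$&$E_6$&$\PGL_2$&$\mathfrak{sl}_2\oplus\mathfrak{sl}_2$&$4,8$\\
8&$E_6$&$2A_2$&$G_2$&$\C^7\oplus\C^7$&$1,2$\\
 &$E_7$&$(A_5)''$&$G_2$&$\C^7\oplus\C^7$&$2,4$\\
 &$E_8$&$E_6$&$G_2$&$\C^7\oplus\C^7$&$4,8$
\end{tabular}
\smallskip
\caption{Spherical Whittaker inductions of simply laced groups}\label{table}
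\end{table}

The columns $N$ and $j$ are read off from the standard representation in the classical cases. In the exceptional cases they come from the usual dual pairs. For example, $\mathfrak e_8=\mathfrak g_2\oplus\mathfrak f_4\oplus(\C^7\otimes\C^{26})$. Here $f$ is regular in $\mathfrak g_2$ in row 6, and regular in $\mathfrak f_4$ in row 8.

The following classification is not new; compare \cite{GW}. We indicate how to check it.

\begin{prp}\label{list}
Up to automorphisms of $G$, Table \ref{table} lists all spherical Whittaker inductions of adjoint simple groups of type $A$, $D$ and $E$.
\end{prp}

\begin{proof}
The group $S$ is spherical in $G$ if and only if $S_0$ is spherical in $L$. Since $L/S_0$ is open in $\g_{-2}$, this means that $\g_2$ is a multiplicity free $L$-module. Such modules are classified in \cite{Kac,BR,Le}. In particular, an indecomposable one has at most two irreducible summands. Here two summands are linked when some simple factor of $L$ acts nontrivially on both.

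In type $A$, we have $\g_2=\bigoplus\Hom(V_i,V_{i+1})$, where the $V_i$ are the eigenspaces of $h$. Their dimensions form a symmetric unimodal sequence. The classification allows only
\[
 (1,\dots,1,m,1,\dots,1),\qquad (n,n),\qquad (2,2,2).
\]

In type $D$ with odd parts, the last summand is $\C^a\otimes\C^b$ under $\GL_a\times\SO_b$, with $a\le b$. This leaves the hooks, and $[3,3]$ in $D_3=A_3$. With even parts, the last summand is $\wedge^2\C^a$. This leaves $[2^{2n}]$, $[4,4]$ and $[6,6]$, and triality carries $[4,4]$ to a hook.

In type $E$, sphericity implies $\dim L\le2\dim S_0+\operatorname{rank}G$. Outside the table, the nonzero even orbits satisfying this are $A_2$ in each of the three groups, $(A_3+A_1)''$ in $E_7$, and $D_5$ in $E_8$. For them $\g_2$ contains $\wedge^3\C^6$, the half-spin module of $D_6$, the $56$-dimensional module of $E_7$, or the module $\C^{16}\oplus\C^{10}$ of $D_5$. None of these is multiplicity free.
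\end{proof}

\subsection{Nilpotent elements of the slice}
In this subsection $G$ may be any connected reductive group, and $S$ is assumed spherical. Then $S$ has finitely many orbits on the flag variety $\CB$.

\begin{lem}\label{dim}
Let $\CO$ be a nilpotent orbit and $\epsilon\in\{0,1\}$. Then
\[
 \dim\big(\CO\cap(\epsilon f+\s^\perp)\big)\le\tfrac12\dim\CO .
\]
Consequently $\dim(\CO\cap\Sigma)\le\frac12(\dim\CO-\dim\CO_f)$, where $\CO_f$ is the orbit of $f$.
\end{lem}

\begin{proof}
Consider the pairs $(\fb,X)$ with $\fb\in\CB$ and $X\in\fb^\perp\cap(\epsilon f+\s^\perp)$. The fibre over $\fb$ is empty or an affine space under $(\fb+\s)^\perp$, whose dimension is the codimension of the $S$-orbit of $\fb$. So the set of pairs has dimension at most $\dim\CB$. The fibre over $X\in\CO$ is a Springer fibre, of dimension $\dim\CB-\frac12\dim\CO$. This gives the first claim. The second follows from \eqref{slice}, since $\dim U=\frac12\dim\CO_f$.
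\end{proof}

\begin{lem}\label{null}
An element $X\in\Sigma$ is nilpotent if and only if $f$ lies in the closure of its $S_0^0$-orbit. Equivalently, $X-f$ lies in the null cone of $S_0^0$ on $N$.
\end{lem}

\begin{proof}
If $f$ lies in the closure, all $G$-invariant polynomials without constant term vanish at $X$. For the converse, we must show that a nilpotent $X\in\Sigma$ with closed $S_0^0$-orbit equals $f$.

The stabilizer of $X$ in $S_0^0$ is reductive. Let $T_1$ be a maximal torus of it, and let $M$ be the centralizer of $T_1$ in $G$. Then $M$ contains the triple and $X$, and $S\cap M$ is the group attached to the triple in $M$. Each $S$-orbit on $\CB$ meets the fixed locus of $T_1$ in finitely many $(S\cap M)^0$-orbits, by comparison of tangent spaces. Hence $S\cap M$ is spherical in $M$.

The stabilizer of $X$ in $S\cap M$ has identity component $T_1$, and $T_1$ acts trivially on $\CB_M$. So the $(S\cap M)$-orbit of $X$ has dimension at least $\dim\CB_M$. If $X\ne f$, some $S_0^0$-invariant on $\Sigma$ of positive Kazhdan degree is nonzero at $X$. The Kazhdan action then sweeps this orbit into a set of dimension greater than $\dim\CB_M$. That set lies in a single nilpotent $M$-orbit, which contradicts Lemma \ref{dim} for $M$.
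\end{proof}

\section{A support theorem}\label{char}

In this section and in \S\ref{crit-sec}, $G$ is an adjoint semisimple group of any type, and $S$ is spherical. For $\epsilon\in\{0,1\}$, define
\[
 \CZ_\epsilon=\{(g,X)\in G\times\g\mid X\text{ is nilpotent, and }X,\ \Ad(g^{-1})X\in\epsilon f+\s^\perp\}.
\]
Consider the part of $\CZ_\epsilon$ where $X$ lies in a given orbit $\CO$. The map
\begin{equation}\label{torsor}
 (g,X)\mapsto(X,\Ad(g^{-1})X)
\end{equation}
makes it a bundle over $\big(\CO\cap(\epsilon f+\s^\perp)\big)^2$, whose fibres are cosets of centralizers. Hence Lemma \ref{dim} gives
\begin{equation}\label{dimZ}
 \dim\CZ_\epsilon\le\dim G .
\end{equation}

\begin{thm}\label{support}
Let $T\neq0$ be a $Z(\g)$-finite generalized function which satisfies \eqref{equiv} and vanishes on $\Omega(\K)$. Then $\CZ_1$ has an irreducible component of dimension $\dim G$ which does not meet $\Omega\times\g$.
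\end{thm}

\begin{proof}
Embed $G$ as a closed subvariety of $V=\operatorname{End}(\g)$, and put $n=\dim V$. The group $G\times G$ acts linearly on $V$, with determinant one. Push $T\,dg$ forward to a distribution on $V(\K)$, and take its germ at a point of its support. The annihilator of this germ is a proper left ideal $I$ of the Weyl algebra $A_n$. It contains the following elements.
\begin{itemize}
\item[(1)] The polynomials that vanish on $G$.
\item[(2)] A power of each polynomial that vanishes on $G\setminus\Omega$. Indeed the germ has finite order.
\item[(3)] The operators $\lambda_Y-c\la f,Y\ra$ and $\lambda'_Y-c\la f,Y\ra$ for $Y\in\s$. Here $\lambda_Y$ and $\lambda'_Y$ are the linear vector fields of left and right multiplication by $Y$, and $c\neq0$ depends only on $\psi$.
\item[(4)] A monic polynomial in each $z\in Z(\g)$, where $z$ acts through the fields $\lambda_Y$.
\end{itemize}

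Conjugation by $\rho(t)$ grades $A_n$. Call this grading the $\rho$-degree, and choose its sign so that $\lambda_Y$ and $\lambda'_Y$ have $\rho$-degree $-j$ for $Y\in\g_{2j}$. Choose the coordinates $x_i$ homogeneous, of $\rho$-degree $m_i$. For $0\le\theta\le1$, let $\omega_\theta$ be the weight in which $x_i$ has degree $\theta m_i$ and $\partial_i$ has degree $1-\theta m_i$. Thus the $\omega_\theta$-degree of a monomial is its order plus $\theta$ times its $\rho$-degree. Let $\Ch_\theta\subset T^*V$ be the zero set of $\ini_{\omega_\theta}I$.

Identify $T^*G$ with $G\times\g$, so that $\lambda_Y$ and $\lambda'_Y$ have symbols $c\la X,Y\ra$ and $c\la\Ad(g^{-1})X,Y\ra$ at $(g,X)$. Let $\widetilde\CZ_\epsilon$ be the preimage of $\CZ_\epsilon$ under $T^*V|_G\to T^*G$. By \eqref{dimZ} it has dimension at most $n$.

The ideals of $G$ and of $G\setminus\Omega$ are graded. So (1) and (2) show that $\Ch_\theta$ lies over $G\setminus\Omega$. Elements of $Z(\g)$ have $\rho$-degree zero, so (4) shows that $X$ is nilpotent on $\Ch_\theta$. In (3) the constant term is zero unless $Y$ has a component in $\g_2$. For $Y\in\g_2$ the vector fields have degree $1-\theta$. The constant is therefore of lower degree when $\theta<1$, and of the same degree when $\theta=1$. It follows that
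\[
 \Ch_\theta\subset\widetilde\CZ_0\quad(\theta<1),\qquad \Ch_1\subset\widetilde\CZ_1 .
\]
By Lemma \ref{initial}(a), for rational $\theta$ the set $\Ch_\theta$ is a union of $n$-dimensional irreducible components of $\widetilde\CZ_0$ or $\widetilde\CZ_1$, respectively. It remains to prove that $\Ch_1$ is not empty.

Let $\theta<1$. We claim that the radical of $\ini_{\omega_\theta}I$ is graded by the $\rho$-degree. If $\theta$ is irrational, the $\omega_\theta$-degree of a monomial determines its $\rho$-degree, so the ideal itself is graded. Suppose that $\theta$ is rational. The variety $\widetilde\CZ_0$ is stable under conjugation by $\rho(t)$, because $\rho(t)$ normalizes $\s$. So is each of its components, and hence so is $\Ch_\theta$. The claim follows.

If an ideal has graded radical, its initial ideals for the grading and for the opposite grading have that same radical. By Lemma \ref{initial}(b), the set $\Ch_\theta$ is therefore locally constant in $\theta\in[0,1)$. So it equals $\Ch_0$ throughout this interval. Now $\Ch_0$ is the ordinary characteristic variety of the nonzero module $A_n/I$, and is not empty.

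If $\Ch_1$ were empty, $I$ would contain $1+D$, where all monomials of $D$ have negative $\omega_1$-degree. They would still have negative $\omega_\theta$-degree for $\theta$ close to $1$. Then $\Ch_\theta$ would be empty, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{lag}

\subsection{A criterion}\label{crit-sec}

\begin{dfn}
A \emph{Lagrangian} of a nilpotent orbit $\CO$ is an irreducible component of $\CO\cap\Sigma$ of dimension $\frac12(\dim\CO-\dim\CO_f)$.
\end{dfn}

Every Lagrangian is stable under $S_0^0$ and under the Kazhdan action.

\begin{prp}\label{criterion}
Assume the following two conditions.
\begin{itemize}
\item[(i)] Each nilpotent orbit has at most one Lagrangian.
\item[(ii)] Each Lagrangian contains a point $X$ for which there is a cocharacter $\gamma$ of $S_0$ with
\[
 \lim_{t\to0}\Ad(\gamma(t))X=f\quad\text{and}\quad Z(X)\subset Z(X)^0P_\gamma .
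\]
\end{itemize}
Then every $Z(\g)$-finite generalized function which satisfies \eqref{equiv} and vanishes on $\Omega(\K)$ is zero.
\end{prp}

\begin{proof}
By Theorem \ref{support}, it suffices to show that every component $\Lambda$ of $\CZ_1$ of dimension $\dim G$ meets $\Omega\times\g$. The variety $\CZ_1$, and hence $\Lambda$, is stable under the following actions of connected groups:
\begin{gather*}
 (g,X)\mapsto(s g s^{-1},\Ad(s)X)\quad(s\in S_0^0),\qquad (g,X)\mapsto(\exp(tX)g,X),\\
 (g,X)\mapsto(\rho(t)g\rho(t)^{-1},\,t\Ad(\rho(t))X).
\end{gather*}

Let $\CO$ be the orbit which contains $X$ for generic $(g,X)\in\Lambda$. By \eqref{slice} and Lemma \ref{dim}, the part of $\Lambda$ over $\CO$ is an irreducible component of the bundle \eqref{torsor} over $(U\cdot\Lambda_1)\times(U\cdot\Lambda_2)$, where $\Lambda_1,\Lambda_2$ are Lagrangians of $\CO$. By (i), $\Lambda_1=\Lambda_2$. The connected components of the fibres form a finite \'etale covering of the irreducible base. So this part of $\Lambda$ maps onto the base, and is a union of connected components of fibres.

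Take $X\in\Lambda_1$ and $\gamma$ as in (ii). Then $\Lambda$ contains $Z(X)^0z\times\{X\}$ for some $z\in Z(X)$, and we may choose $z\in P_\gamma$. Conjugate by $\gamma(t)$ and let $t\to0$. This gives a point $(z_1,f)\in\Lambda$ with $z_1\in Z(f)$.

We have $Z(f)=S_0\ltimes(Z(f)\cap\bar U)$. Applying the third action with $t\to\infty$, we obtain $(z_0,f)\in\Lambda$ with $z_0\in S_0$. Finally $(\exp(f)z_0,f)\in\Lambda$, and $\exp(f)z_0\in\Omega$.
\end{proof}

Condition (ii) holds for the Lagrangian $\{f\}$, with $\gamma$ trivial. By Lemma \ref{null} and the Hilbert-Mumford criterion, it also holds whenever $Z(X)$ is connected.

We now verify (i) and (ii) for every row of Table \ref{table} except row 1. In row 0 the only nilpotent element of $\Sigma$ is $f$, and there is nothing to prove.

\subsection{Rows 2 to 6}

\begin{lem}\label{rows26}
Conditions (i) and (ii) hold in rows 2 to 6.
\end{lem}

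\begin{proof}
Write a nilpotent element of $\Sigma$ as $X=f+B$, with $B$ in the null cone of $N$.

In row 2, the nonzero null vectors form one $S_0$-orbit. For such $B$ the partition of $X$ is $[2r+3,1^{k-2}]$. Since $k-2$ is odd, the centralizer of $X$ in the adjoint group is connected.

In rows 3 and 4, we have $X=\left(\begin{smallmatrix}0&B\\1&0\end{smallmatrix}\right)$ in the standard representation, where $B$ is a nilpotent element of $J$. The $S_0$-orbit of $B$ is determined by its Jordan type, and the partition of $X$ is obtained by doubling the length of each block. So each nilpotent orbit meets $\Sigma$ in at most one $S_0$-orbit. The centralizers are connected: this is always so in type $A$, and it holds in type $D$ when all parts are even.

In row 5, the null cone consists of three $F_4$-orbits, of dimensions $0$, $16$ and $24$. The closure of a Lagrangian is the closure of one of them. Their dimensions are distinct, so (i) holds. As $\dim\CO_f=54$, a Lagrangian other than $\{f\}$ belongs to an orbit of dimension $86$ or $102$. These orbits are $(A_3+A_1)''$, $(A_5)''$ and $D_4+A_1$, and all have connected centralizers.

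In row 6, the null cone of $J_0$ consists of three $S_0$-orbits, and each of them meets the Jordan subalgebra $M_3$. So $X$ is conjugate into the slice of the Levi subgroup of type $E_6$. In $E_6$ we have $\dim\CO_f=60$, and the nonzero nilpotent orbits in $\mathfrak{sl}_3$ have dimensions $4$ and $6$. By Lemma \ref{dim}, the $E_6$-orbit of $X$ has dimension at least $68$ or $72$, respectively. In the first case $X$ is fixed by a torus of $\PGL_3$, so it is not distinguished in $E_6$. Thus the three $S_0$-orbits lie in the three orbits $D_4$, $D_5$ and $E_6$. These have connected centralizers in each of the three adjoint groups.
\end{proof}

\subsection{Rows 7 and 8}
Here $N=W\oplus W$, where $W$ is the quadratic space of imaginary quaternions or imaginary octonions. The two copies have distinct Kazhdan weights $j_1+1<j_2+1$. The null cone consists of the pairs $(u,v)$ which span a totally isotropic subspace.

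The group $S_0$ is transitive on nonzero isotropic vectors. In row 8 there are two $G_2$-orbits of isotropic planes. The \emph{special} planes, on which the product vanishes, form an orbit of dimension $5$, and the others form an orbit of dimension $7$. In both cases the stabilizer of a plane is transitive on its bases. Hence the nonzero irreducible closed subsets of the null cone which are stable under $S_0$ and the Kazhdan action are as follows.
\[
\begin{array}{l|c|c}
 &\text{dimension in row 7}&\text{dimension in row 8}\\\hline
 N_1=\{(u,0)\},\ N_2=\{(0,v)\}&2&6\\
 N_3:\ u,v\text{ linearly dependent}&3&7\\
 N_4:\ u,v\text{ in a special plane}&&9\\
 N_5:\text{ the whole null cone}&&11
\end{array}
\]

In row 8, let $\gamma$ be a long coroot of $G_2$. Its weights on $W$ are $1,1,0,0,0,-1,-1$. The weight one space is a special plane, and the weight zero space consists of the imaginary elements of a quaternion subalgebra. The centralizer $M$ of $\gamma$ in $G$ is a Levi subgroup of type $A_5$, $D_6$ or $E_7$. In $M$, the triple is the one in row 7. Every element of $N_3$ is $G_2$-conjugate to one fixed by $\gamma$. In row 7 we put $M=G$.

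\begin{lem}\label{distinct}
Let $u\in W$ be nonzero and isotropic. Then $X_1=f+(u,0)$ and $X_2=f+(0,u)$ are not conjugate in $G$. Consequently (i) holds in rows 7 and 8.
\end{lem}

\begin{proof}
We may assume that $X_1,X_2\in\mathfrak m$.

If $M$ has type $A_5$, then on $\C^3\otimes\C^2$ we have $X_1=f\otimes1+e\otimes u$ and $X_2=f\otimes1+e^2\otimes u$. Their kernels have dimensions $2$ and $1$. So $X_2$ is distinguished in $M$ and $X_1$ is not. Their centralizers in $G$ therefore have different ranks.

If $M$ has type $D_6$ or $E_7$, every nilpotent $M$-orbit strictly above that of $f$ is distinguished. These orbits are $[7,5]$, $[9,3]$, $[11,1]$, and $E_7(a_2)$, $E_7(a_1)$, $E_7$, respectively. So $X_1$ and $X_2$ are distinguished in $M$. Let $h_0\in\s_0\cap[\mathfrak m,\mathfrak m]$ be a coroot with $[h_0,u]=-2u$. The semisimple element $h_i=h+(j_i+1)h_0$ of $[\mathfrak m,\mathfrak m]$ satisfies $[h_i,X_i]=-2X_i$. Since $X_i$ is distinguished, $h_i$ is conjugate to the neutral element of an $\mathfrak{sl}_2$-triple for $X_i$. As $h\perp h_0$ and $j_1<j_2$, the elements $h_1$ and $h_2$ have different lengths. So $X_1$ and $X_2$ are not conjugate in $G$.

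Two Lagrangians of one orbit have the same dimension, and $N_1$, $N_2$ are the only members of the list with equal dimensions. This proves (i).
\end{proof}

\begin{lem}\label{rows78}
Condition (ii) holds in rows 7 and 8.
\end{lem}

\begin{proof}
In row 7, $\CO_f$ has codimension $6$ in the nilpotent cone. So a Lagrangian other than $\{f\}$ belongs to the subregular or the regular orbit. These have connected centralizers in the adjoint groups of type $A_5$, $D_6$ and $E_7$.

In row 8, $\CO_f$ has dimension $48$, $102$ or $216$, and codimension $24$ in the nilpotent cone. Let $\CO$ have a Lagrangian with closure $f+N_i$, so that $\dim\CO=\dim\CO_f+2\dim N_i$. If $i=5$, then $\CO$ is subregular, and its centralizers are connected.

If $i\le3$, then $\CO$ meets $\mathfrak m$, so it is not distinguished. The orbits of dimension $\dim\CO_f+12$ or $\dim\CO_f+14$ which are not distinguished are
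\[
 A_4,\ D_4,\ A_4+A_1\ \text{ in }E_6;\qquad A_6,\ D_5+A_1,\ D_6(a_1)\ \text{ in }E_7;\qquad E_7(a_1)\ \text{ in }E_8 .
\]
All of them have connected centralizers.

Finally let $i=4$. Then $\CO$ has dimension $66$, $120$ or $234$. It is $E_6(a_3)$ in $E_6$, one of $E_6$ and $E_7(a_3)$ in $E_7$, and $E_8(a_3)$ in $E_8$. Each of these orbits is even, and its Jacobson-Morozov parabolic subgroup has a Levi factor of type $3A_1$. Take $X=f+(u,v)$, where $u,v$ is a basis of the weight one space of $\gamma$. Then $X$ lies in the Lagrangian, and $\Ad(\gamma(t))X\to f$ as $t\to0$.

Let $Q\subset P_\gamma$ be the parabolic subgroup generated by $\bar P\cap M$ and the unipotent radical of $P_\gamma$. Its Levi factor $L\cap M$ has type $3A_1$, and its nilradical contains $X$. This nilradical has dimension $\frac12\dim\CO$, so $\CO$ is the Richardson orbit of $Q$.

There is one conjugacy class of Levi subgroups of type $3A_1$ in $E_6$ and in $E_8$. In $E_7$ there are two, with distinct Richardson orbits $E_6$ and $E_7(a_3)$. Hence $L\cap M$ is conjugate to the Jacobson-Morozov Levi subgroup of $\CO$. For a Richardson element $X$ of $Q$, the index of $Z(X)\cap Q$ in $Z(X)$ depends only on the conjugacy class of the Levi factor \cite[\S7]{BK}. For the Jacobson-Morozov parabolic subgroup this index is $1$. Therefore $Z(X)\subset Q\subset P_\gamma$.
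\end{proof}

Conditions (i) and (ii) concern only the complex group. So Theorem \ref{thmB} follows from Proposition \ref{list}, Proposition \ref{criterion} and Lemmas \ref{rows26}, \ref{distinct} and \ref{rows78}. \qed

\section{The linear models}\label{linear}

In this section $G$ is split and the triple is in one of rows 2 to 7.

\subsection{An anti-involution}
Define an involutive $\K$-automorphism $\iota$ of $G$, which fixes the triple and $S_0$ pointwise, as follows.
\begin{itemize}
\item In row 2, $\iota$ is conjugation by the orthogonal transformation which is $1$ on the Jordan block of size $2r+1$ and $(-1)^{r+1}$ on its complement.
\item For $A_5$ in row 7, $\iota$ fixes the symplectic group of the product form on $\C^3\otimes\C^2$, where $\C^3$ is orthogonal and $\C^2$ is symplectic.
\item In the other cases $\iota=1$.
\end{itemize}
Put
\[
 \sigma(g)=\iota\big(\rho(-1)g^{-1}\rho(-1)\big).
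\]
This anti-involution preserves $S$ and $\chi_S$. For $l\in L$ we have
\[
 \sigma(lw)=l^*w,\quad\text{where}\quad l^*=w\,\iota(l)^{-1}w^{-1}.
\]

Each element of $\g^e\cap\g_{2j}$ generates an $\mathfrak{sl}_2$-module whose zero weight line lies in $\fl$. The element $w$ acts on that line by $(-1)^j$. The integers $j$ that occur in $\fa$ are odd, except for $A_5$ in row 7. In that case they are $1$ and $2$, and $\iota$ acts by $(-1)^{j+1}$ on $\fa$ and by $(-1)^j$ on $N$. Together with the last column of Table \ref{table}, this gives the action of $*$ on $\fl$.
\begin{itemize}
\item In rows 2 to 6, it is $-1$ on $\s_0$ and $+1$ on $\fl\cap\s_0^\perp$.
\item In row 7, it is $-1$ on $[\fl,\fl]\cong\mathfrak{sl}_2^{\,3}$ and $+1$ on the center of $\fl$.
\end{itemize}

\begin{prp}\label{core}
Every tempered bi-$S_0(\K)$-invariant generalized function $t$ on $L(\K)$ is invariant under $*$.
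\end{prp}

We shall use three known results.
\begin{itemize}
\item[(A)] If $E$ is a quadratic space over $\K$ and $k<\dim E$, every tempered $\SO(E)$-invariant distribution on $E^k$ is $\mathrm O(E)$-invariant \cite[Theorem C.7]{Pr}.
\item[(B)] Every tempered bi-$\Sp_{2n}(\R)$-invariant distribution on $\GL_{2n}(\R)$ is invariant under the symplectic adjoint \cite{AS}.
\item[(C)] If $p,q\ge2$, every $\SO(p,q)^0$-invariant distribution on $\R^{p+q}$ is $\mathrm O(p,q)$-invariant \cite{Te}.
\end{itemize}

\subsection{Row 7}
As in \cite{JSZ}, the argument rests on (A). The adjoint group of $L$ is $\PGL_2^3$, and $S_0$ maps isomorphically onto its diagonal. Let
\[
 \widetilde L=L\times_{\PGL_2^3}\GL_2^3 ,
\]
and let $D$ be the quotient of $\widetilde L$ by its derived group $\SL_2^3$. The map $\widetilde L(\K)\to L(\K)$ is a surjective submersion, by Hilbert's Theorem 90. The natural map $\widetilde L\to D\times M_2^3$ is a closed embedding. The anti-involution $*$ lifts to $\widetilde L$. It acts trivially on $D$, and by the adjugate on each copy of $M_2$.

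Pull $t$ back to $\widetilde L(\K)$, push it forward to $D(\K)\times M_2(\K)^3$, and integrate against a test function on $D(\K)$. The result is a tempered distribution on $M_2(\K)^3$. It is invariant under simultaneous left and right multiplication by $\SL_2(\K)$, and under conjugation by $\GL_2(\K)$. These generate the special orthogonal group of the quadratic space $(M_2(\K),\det)$. By (A), the distribution is invariant under the adjugate. Hence $t$ is invariant under $*$.

\subsection{Rows 2 to 6}
Here $\g_2=J\oplus\C^m$ and $L=\Str(J)^0\times\GL_1^m$. The group $\Str(J)$ is the structure group of the split Jordan algebra $J$ of the table. In row 2, $J$ is the Jordan algebra of a split quadratic form of dimension $k+1$. The group $S_0$ is the stabilizer in $\Str(J)^0$ of $1\in J$. The map $*$ is the adjoint for the trace form on the first factor, and the identity on the second. After integrating against test functions on $(\K^\times)^m$, we may assume that $m=0$.

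If $J=M_n$, then $L(\K)$ consists of the maps $z\mapsto azb$, and $*$ interchanges $a$ and $b$. The function $t$ is the pullback, by $(a,b)\mapsto ab$, of a generalized function invariant under conjugation. So it is symmetric in $a$ and $b$.

If $J=\mathrm{Alt}_{2n}$ and $\K=\R$, then $L(\R)$ is the product of $\GL_{2n}(\R)/\{\pm1\}$ and the scalars $\pm1$ on $J$. In this case we apply (B).

In the remaining cases, either $\K=\C$, or $\K=\R$ and $J$ has rank two or dimension $27$. Suppose that $t\ne0$ and $t^*=-t$. The support of $t$ is closed and bi-invariant, so it contains an element $l$ for which $x=l\cdot1$ is semisimple.

Let $J_x$ be the sum of the Peirce $1$-spaces of the spectral idempotents of $x$. Let $\fn\subset\fl$ be the space of multiplication operators by elements of $J_x$. The operator $ll^*$ is the quadratic representation $\mathrm P(x)$, and $\fn$ is its fixed space in $\fl\cap\s_0^\perp$. Thus $\fn$ is the orthogonal complement of $\s_0+\Ad(l)\s_0$, and is nondegenerate. The elements $\exp(Y)l$, where $Y\in\fn(\K)$ has small eigenvalues, form a slice to the double coset of $l$. Let $t_\fn$ be the restriction of $t$ to this slice. It is nonzero, and invariant under the stabilizer of $x$ in $S_0(\K)$.

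Over $\C$, choose a square root $y\in\C[x]$ of $x$. Then $l\in\mathrm P(y)S_0$, the element $\mathrm P(y)$ is fixed by $*$, and it centralizes $\fn$. If $\K=\C$ we may therefore take $l=\mathrm P(y)$. Then $*$ fixes the slice pointwise, so $t_\fn=-t_\fn$. This is a contradiction. The same argument applies when $\K=\R$ and $x$ is a scalar.

Now let $\K=\R$ and let $x$ not be a scalar. By the previous paragraph, $x$ and $l^*\cdot1$ are conjugate under $S_0(\C)$. They are then conjugate under $S_0(\R)$. In rank two this is Witt's theorem. In dimension $27$, the element $x$ has a real primitive spectral idempotent, and $F_4(\R)$ is transitive on primitive idempotents \cite[Chapter 5]{SpV}. The stabilizer $\Spin(5,4)$ is transitive on the vectors of any given nonzero norm in $\R^{5,4}$.

Thus $l^*=s\,l\,s'$ with $s,s'\in S_0(\R)$. For $Y\in\fn(\R)$ we get
\[
 (\exp(Y)l)^*=s\exp(\varphi Y)\,l\,s',\qquad \varphi=\Ad(ls').
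\]
The map $\varphi$ is an isometry of $\fn(\R)$, and $t_\fn\circ\varphi=-t_\fn$. For every $l_1\in L$, the elements $l_1\cdot1$ and $l_1^*\cdot1$ have the same eigenvalues. Hence $\varphi$ preserves the trace on each simple factor of $J_x$, and so it fixes the center of $J_x$ pointwise.

The orthogonal complement of that center is zero, unless $\dim J=27$ and $x$ has exactly two distinct eigenvalues. In that case it is $\R^{5,4}$, and the stabilizer of $x$ acts on it through $\SO(5,4)^0$. Apply (C), after multiplying by an invariant cutoff function. In all cases we find $t_\fn\circ\varphi=t_\fn$, which is again a contradiction. The proof of Proposition \ref{core} is complete. \qed

\section{Proof of Theorem \ref{thmA}}\label{proofA}

\begin{proof}[Proof of Corollary \ref{corC}]
Let $T$ be tempered and $Z(\g)$-finite, and let it satisfy \eqref{equiv}. Then $T-T\circ\sigma$ has the same properties. On
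\[
 \Omega(\K)=U(\K)\times L(\K)w\times U(\K)
\]
we have $T=\chi_S\otimes t\otimes\chi_S$, where $t$ is tempered and bi-$S_0(\K)$-invariant. By assumption $t$ is $\sigma$-invariant, so $T-T\circ\sigma$ vanishes on $\Omega(\K)$. By Theorem \ref{thmB} it is zero. Now apply Proposition \ref{GK}.
\end{proof}

From now on $G$ is split. In each row of the table, $L(\K)$ is transitive on the $\K$-points of the open $L$-orbit in $\g_{-2}$. This is clear in rows 0 and 1. In rows 2 to 6 it is the transitivity of $\Str(J)^0(\K)$ on the invertible elements of the split algebra $J$. In rows 7 and 8, the nontrivial class in $H^1(\R,S_0)$ twists the derived group of $L$ into its compact form, so it stays nontrivial in $H^1(\R,L)$. It follows that the $G(\K)$-conjugacy class of $(S,\chi_S)$ depends only on the complex orbit of $f$.

\subsection{Proof of (a)}
Row 0 is Shalika's theorem \cite{Sh}, and row 1 is a case of the uniqueness of Bessel models for general linear groups \cite{JSZ2}. In rows 2 to 7, Corollary \ref{corC} and Proposition \ref{core} give
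\[
 \dim\Hom_{S(\K)}(\pi,\chi_S)\cdot\dim\Hom_{S(\K)}(\pi^\vee,\chi_S^{-1})\le1 .
\]
The Chevalley involution $C$ preserves each complex nilpotent orbit. So the pair $(C(S),\chi_S^{-1}\circ C)$ is $G(\K)$-conjugate to $(S,\chi_S)$. Since $\pi^\vee\cong\pi\circ C$, the two factors above are equal. This proves (a).

\subsection{Proof of (b)}
In row 8 the derived group of $L$ is $\Spin_8$. The two $8$-dimensional summands of $\g_2$ may be identified with the split octonions $\mathbb O$, so that $S_0=G_2$ acts by automorphisms and $L$ preserves the set
\[
 Y=\{(x,y)\in\mathbb O^2\mid x,y\ne0,\ \ \mathrm N(x)=\mathrm N(y)=0,\ \ xy=0\}.
\]
Here $\mathrm N$ is the norm. The quotient of $Y$ by the two scalings is a flag variety $L/Q$, where $Q$ has a Levi factor of type $A_2$. Let $\tau_{a,b}$ be the space of smooth functions $\phi$ on $Y(\K)$ with
\[
 \phi(sx,ty)=|s|^{-a}|t|^{-b}\phi(x,y).
\]
This is a representation of $L(\K)$ induced from a character of $Q(\K)$.

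Let $Y_1\subset Y$ be defined by $\tr x=\tr y=1$. On $Y_1$ the element $x$ is a primitive idempotent. These idempotents form the homogeneous space $G_2/\SL_3$. Given $x$, the Zorn matrix model shows that the possible $y$ are $1-x+v$, where $v$ runs through a three-dimensional Peirce space of $x$. Thus
\[
 Y_1(\K)=G_2(\K)\times_{\SL_3(\K)}\K^3 .
\]

This space carries two linearly independent $G_2(\K)$-invariant measures: one on the total space and one on the zero section. Both come from algebraic volume forms on closed affine subvarieties of $\mathbb O^2$, so both have polynomial growth. For $\operatorname{Re}a$ and $\operatorname{Re}b$ large, they define continuous invariant functionals $\ell_1,\ell_2$ on $\tau_{a,b}$. These are linearly independent, because every compactly supported smooth function on $Y_1(\K)$ extends to an element of $\tau_{a,b}$.

Let $\nu$ be an unramified character of $L(\K)$, and set
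\[
 \pi=\Ind_{\bar P(\K)}^{G(\K)}(\tau_{a,b}\otimes\nu).
\]
When $\operatorname{Re}\nu$ is far enough in the cone of convergence, the Jacquet integrals
\[
 \Phi\mapsto\int_{U(\K)}\ell_i(\Phi(u))\,\chi_S(u)^{-1}\,du\qquad(i=1,2)
\]
converge and define elements of $\Hom_{S(\K)}(\pi,\chi_S)$. Evaluation on sections supported in $\bar P(\K)U(\K)$ shows that they are linearly independent.

The representation $\pi$ is induced from a character of a parabolic subgroup with Levi factor of type $A_2$. As $(a,b,\nu)$ varies, this character runs through a set of unramified characters with nonempty interior. Outside a countable union of hyperplanes, $\pi$ is irreducible \cite{SV}. This proves (b), and completes the proof of Theorem \ref{thmA}. \qed

\section{Some consequences}\label{misc}

\subsection{Relative characters on the open cell}
Let $G$ and $S$ be as in Theorem \ref{thmB}, and let $\pi$ be an irreducible Casselman-Wallach representation of $G(\K)$. Take nonzero functionals in $\Hom_{S(\K)}(\pi,\chi_S)$ and $\Hom_{S(\K)}(\pi^\vee,\chi_S^{-1})$. Their generalized matrix coefficient is nonzero and $Z(\g)$-finite, and satisfies \eqref{equiv}. By Theorem \ref{thmB}, it is nonzero on some test function supported in $\Omega(\K)$. So at archimedean places, a relative trace formula for any of these models loses no distinguished representation when its test functions are supported in the open cell. This holds for every real form, and in row 8 as well.

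\subsection{Other types}
Proposition \ref{criterion} is not restricted to simply laced groups. For example, take $G=F_4$ and the orbit $\widetilde A_2$, which has dimension $30$. Then $S_0=G_2$ and $N=\C^7$. The only possible Lagrangian other than $\{f\}$ has dimension $6$, and belongs to an orbit of dimension $42$. Such an orbit is $B_3$ or $C_3$, and has connected centralizers. Hence the conclusion of Theorem \ref{thmB} holds for this model too.

\subsection{What is not proved}
We have not classified the unique models for groups that are not simply laced, nor for real forms that are not split. For non-split real forms of simply laced groups, hooks of type $A$ apart, Corollary \ref{corC} reduces uniqueness to a symmetry statement on $L(\R)$. For hooks of type $A$ our criterion does not apply, and we have relied on \cite{JSZ2}. Nilpotent orbits that are not even lead to models of Fourier-Jacobi type, which we have not considered.

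\end{document}
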